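# Near-linear packing–covering duality for all labelled minors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every fixed labelled graph $H$, the $H$-minors and the $H$-subdivisions have the half-integral Erdős–Pósa property with a bound $O_H(k\log^a k)$, where $a$ is an absolute constant. The best previously stated bound was $2^{k^{O_H(1)}}$, for unlabelled minors. We also give a polynomial-time $O(\log\mathrm{OPT}\,\log\log\mathrm{OPT})$-approximation for vertex deletion to any fixed minor-closed class, including vertex planarization. Both results rest on one structural fact: the vertices that lie on every solution of a disjoint paths problem have a balanced separator of bounded size.

## 1. Introduction

### Previous results

Robertson and Seymour [18] proved that $H$-minors have the Erdős–Pósa property exactly when $H$ is planar. The bound is then $O(k\log k)$, by Cames van Batenburg, Huynh, Joret and Raymond [3]. Bruhn, Joos and Schaudt [2] characterised the 2-connected labelled graphs with the property, and Protopapas, Thilikos and Wiederrecht [16] settled the case of colorful minors. These results show that the property fails for most patterns.

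Thomas conjectured that the duality holds for every $H$ if each vertex may be used twice. Liu [13] proved this, even for subdivisions with labelled branch vertices, but without an explicit bound. Paul, Protopapas, Thilikos and Wiederrecht [15] obtained $2^{k^{O_H(1)}}$ for unlabelled minors, which is the best stated bound we know. Recent polynomial bounds for the underlying tools [7] may improve this. That approach, however, needs a wall of order at least $k$, and forcing such a wall takes treewidth $\Omega(k^2)$.

Approximation algorithms show a similar gap. Vertex deletion to a minor-closed class has a constant-factor approximation if the class excludes a planar graph (Fomin, Lokshtanov, Misra and Saurabh [6]). For vertex planarization, Kawarabayashi and Sidiropoulos [10] achieved ratio $n^{\varepsilon}$ in polynomial time and $\log^{O(1)}n$ in quasi-polynomial time. Jansen and Włodarczyk [8] replaced $n$ by OPT in these ratios. To our knowledge, no polylogarithmic ratio in polynomial time was known, even for planarization.

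### New results

Graphs are finite, and $\log$ has base 2. In a *labelled graph* each vertex carries a set of labels, possibly empty. Fix a finite set $\mathcal H$ of non-null labelled graphs. A *model* in a labelled graph $G$ is a subdivision of some $H\in\mathcal H$ in which each branch vertex carries all the labels of the corresponding vertex of $H$. A *half-integral packing* is a list of models, not necessarily distinct, such that each vertex lies in at most two of them.

**Theorem 1.** *There is an absolute constant $a$ such that for every $\mathcal H$ there is a constant $C$ with the following property. For every $k\ge1$, every labelled graph has a half-integral packing of $k$ models, or a set of at most $Ck\log^a(2k)$ vertices meeting all models.*

Let $\tau^*$ be the minimum total weight of a nonnegative vertex weighting that gives every model weight at least 1. By LP duality, $\tau^*$ is also the fractional packing number.

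**Theorem 2.** *For every $\mathcal H$ there is a deterministic polynomial-time algorithm that, given a labelled graph containing a model, finds a set of $O_{\mathcal H}(\tau^*\log(2\tau^*)\log\log(4\tau^*))$ vertices meeting all models.*

Both theorems apply to ordinary minors, to the labelled expansions of [2], and to the colorful minors of [16], with no restriction on $H$. To see this, take a minimal expansion of $H$. Mark its vertices of degree other than two and the ends of the edges between branch sets. On each remaining segment, mark one vertex for each label of $H$ that occurs there. Suppressing the unmarked vertices leaves one of finitely many labelled graphs, and every model of that graph is again an expansion of $H$.

With the Graph Minor Theorem [21] we obtain the following.

**Corollary 3.** *For every fixed minor-closed class, minimum vertex deletion to that class has a polynomial-time $O(\log\mathrm{OPT}\,\log\log\mathrm{OPT})$-approximation.*

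Theorem 1 is optimal up to the value of $a$, and the integrality gap in Theorem 2 is optimal up to the $\log\log$ factor. Indeed, let $H$ contain a cycle and let $G$ be an $n$-vertex cubic expander of logarithmic girth. For $H$-minors we have $\tau^*=O(n/\log n)$. Every hitting set has size $\Omega(n)$, since $H$-minor-free graphs have separators of size $O(\sqrt n)$.

### Methods and credit

Section 2 isolates a property that we call tameness. Section 3 proves that models have it. Section 4 proves Theorem 2, and Sections 5 and 6 prove Theorem 1.

The use of linked separations in Section 3 is in the spirit of [22]. Section 4 uses Seymour's region growing [23] in a round-or-separate scheme, as Bansal, Reichman and Umboh [1] did for treewidth. Section 5 uses the expander embedding of Chekuri and Chuzhoy [4, 5]. Its fixed-point argument is inspired by the Tardos–Kaiser theorems on $d$-intervals [9] and by Lovász's work on connected partitions [14].

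## 2. Tame families

A *balanced separator* for $Z\subseteq V(G)$ is a set $S$ such that each component of $G-S$ contains at most $2|Z|/3$ vertices of $Z$.

Let $\mathcal F$ be a family of non-null subgraphs of $G$. A set $U\subseteq V(G)$ is *feasible* if $G[U]$ contains a member of $\mathcal F$. A vertex $z$ of a feasible set $U$ is *essential* if $U-z$ is not feasible.

**Definition.** For an integer $c\ge1$, the family $\mathcal F$ is *$c$-tame* if, for every feasible $U$, every set of essential vertices of $U$ has a balanced separator of size at most $c$ in $G[U]$.

We use tameness only through the next lemma.

**Lemma 4 (pruning).** *Let $\mathcal F$ be $c$-tame. Let $F\subseteq V(G)$, and let $K_1,\dots,K_g$ be connected sets, each with a root in $K_i\cap F$, such that $F\cup\bigcup_iK_i$ is feasible. Suppose that for every set $S$ of at most $c$ vertices, all but at most $q$ of the $K_i$ avoid $S$ and have their roots in one common component of $G[F]-S$. Then $F\cup\bigcup_{i\in I}K_i$ is feasible for some $I$ with $|I|\le 3q$.*

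*Proof.* Choose connected sets $K_i'\subseteq K_i$ containing the roots, of minimum total size, such that $U=F\cup\bigcup_i K_i'$ is feasible. Let $I=\{i:|K_i'|>1\}$.

For $i\in I$, let $z_i$ be a non-root leaf of a spanning tree of $K_i'$. By minimality, $z_i$ is essential in $U$ and lies in no other $K_j'$. So $\{z_i:i\in I\}$ has size $|I|$ and has a balanced separator $S$ in $G[U]$ with $|S|\le c$. By hypothesis, one component of $G[U]-S$ contains at least $|I|-q$ of the $z_i$. Hence $|I|-q\le 2|I|/3$. ∎

A *separation* of $G$ is a pair $(A,B)$ with $A\cup B=V(G)$ and no edge between $A\setminus B$ and $B\setminus A$. Its *order* is $|A\cap B|$.

## 3. Models are tame

A *linkage* is a union of disjoint paths, which may be single vertices. Their ends are its *terminals*. Two linkages are *equivalent* if they join the same pairs of terminals.

**Theorem 5.** *For every $m$ there is $c$ with the following property. Let $P_0$ be a linkage with at most $m$ paths in a graph $G$, and suppose that every linkage equivalent to $P_0$ contains the set $Z$. Then $Z$ has a balanced separator of size at most $c$.*

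We use two theorems of Robertson and Seymour. The first is the grid theorem for tangles [19], applied to the tangle defined by $Z$.

**(T1)** For every $t$ there is $c\ge t$ such that, if $Z$ has no balanced separator of size at most $c$, then $G$ has a $t$-wall with the following property. Whenever $|S|<t$, the component of $G-S$ containing more than two thirds of $Z$ contains every row of the wall that avoids $S$.

The second is the irrelevant vertex theorem.

**(T2)** For every $m$ there is $r$ such that, for every $r$-wall $W$ in $G$, every linkage with at most $m$ paths is equivalent to one that avoids some vertex of degree three in $W$.

This is the usual combination of three results. The flat wall theorem [20, 11] gives a large clique minor grasped by $W$, or a large subwall that is flat after boundedly many vertices are deleted. In the first case [20, (6.1)] makes every vertex of some branch set irrelevant. In the second case a middle vertex of a subwall is irrelevant by [20, §10] and [22].

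**Lemma 6.** *For all $m$ and $s$, if $W$ is a sufficiently large wall in $G$, then every linkage with at most $m$ paths is equivalent to one that avoids some $s$-subwall of $W$.*

*Proof.* Take $r$ from (T2). Inside $W$ choose an $r$-wall and, around each of its degree-three vertices $b$, an $s$-subwall $C_b$ of $W$ with no terminal. Choose these subwalls disjoint and far apart. Then contracting any connected sets $K_b$ with $b\in K_b\subseteq V(C_b)$ leaves an $r$-wall whose degree-three vertices are the contracted vertices.

Choose the sets $K_b$ maximal such that the contracted graph still has an equivalent linkage. By (T2), one such linkage avoids some contracted vertex $K_b$. It survives the contraction of any further edge of $C_b$ at that vertex, so maximality gives $K_b=V(C_b)$. Lift this linkage to $G$. ∎

*Proof of Theorem 5.* Call a linkage equivalent to $P_0$ a *solution*. Choose $n$ large in terms of $m$, and $c$ large in terms of $m$ and $n$. Suppose that $Z$ has no balanced separator of size at most $c$. We construct a solution that misses a vertex of $Z$.

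**Step 1: bounded treewidth.** By (T1) and Lemma 6, some solution avoids an $n$-subwall $C$ of the wall in (T1). In particular, $C$ is disjoint from $Z$. A set of fewer than $n$ vertices misses a row that passes through $C$, so by (T1) it does not separate $C$ from $Z$. By Menger's theorem there are disjoint paths $Q_1,\dots,Q_n$ in $G-C$, each from a neighbour of $C$ to a vertex of $Z$. Let $Q$ be their union.

Choose a solution $P$ in $G-C$ with the fewest edges outside $Q$, and put $G_0=P\cup Q$. Every solution in $G_0$ uses all edges of $G_0$ outside $Q$, and every cycle of $G_0$ contains such an edge. By Lemma 6, $G_0$ has no large wall. By the grid theorem it has a tree-decomposition with bags of size at most $w$, where $w$ depends only on $m$.

**Step 2: a long chain.** A *chain* of length $t$ is a sequence $(A_0,B_0),\dots,(A_t,B_t)$ of separations of $G_0$ such that:

- the $A_i$ increase, the $B_i$ decrease, and $A_0$ contains all terminals;
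- each *layer* $V(G_0)\setminus(A_{i-1}\cup B_i)$ contains an entire path $Q_j$.

Its *width* is the maximum order of its separations.

Root the decomposition tree. We may assume that each node has at most two children. For a node $u$, let $B_u$ be the union of the bags at and below $u$. Let $A_u$ consist of the terminals, the bag of $u$, and the vertices outside $B_u$. Then $(A_u,B_u)$ is a separation of order at most $w+2m$. Let $\phi(u)$ be the number of paths $Q_j$ that meet $B_u$.

Descend from the root, always to a child of largest $\phi$. The value starts at $n$, ends at most at $w$, and drops from $\phi$ to no less than $(\phi-w)/2$ in one step. So the number of distinct values tends to infinity with $n$.

Select nodes on this path whose successive values differ by more than $w+2m$. If $u,u'$ are successive selected nodes, then some $Q_j$ meets $B_u$ and avoids both $B_{u'}$ and $A_u\cap B_u$. This path lies in the layer between them. We therefore have a chain of width at most $w+2m$ that is as long as we wish.

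**Step 3: a linked chain.** For any prescribed $t$, a long enough chain yields a chain of length $t$ and width at most $p$ with $p$ disjoint $A_0$–$B_t$ paths, for some $p\le w+2m$.

To see this, cut a long chain of width at most $p$ into blocks of $t$ layers, leaving one layer between consecutive blocks. Suppose that the block from index $i$ to index $j$ has no $p$ disjoint $A_i$–$B_j$ paths. Then there is a separation $(A,B)$ of order less than $p$ with $A_i\subseteq A$ and $B_j\subseteq B$. The separation $(A\cap A_j,B\cap B_i)$ also has order less than $p$, and it lies between the two ends of the block. If every block fails in this way, these separations form a long chain of width at most $p-1$, and we repeat.

Call the $p$ disjoint paths $L_1,\dots,L_p$ *strands*. Each strand meets each set $X_i=A_i\cap B_i$ exactly once. So the strands run from $X_0$ to $X_t$, visit the layers in order, and identify each $X_i$ with $[p]$.

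**Step 4: stabilising.** A linkage in $G_0[B_i]$ with terminals in $X_i$ has a *pattern*: the collection of one- and two-element subsets of $[p]$ formed by the ends of its paths. Let $\Pi_i$ be the set of patterns that occur. Moving terminals back along the strands shows that $\Pi_i\supseteq\Pi_{i+1}$. There are boundedly many patterns. By passing to a subchain, still as long as we wish, we may assume that $\Pi_0=\Pi_t$.

Let $L'_1,\dots,L'_p$ be any disjoint paths in $G[(B_0\cap A_t)\cup V(C)]$ such that $L_i'$ has the same ends as $L_i$. We claim:

$(*)$ *Some solution meets the layers only in vertices of $L'_1\cup\dots\cup L'_p$.*

Indeed, the subgraph of $P$ induced on $B_0$ is a linkage with terminals in $X_0$. Realise its pattern in $G_0[B_t]$, move the terminals back to $X_0$ along the $L_i'$, and substitute the result into $P$.

**Step 5: shifting the strands.** In each layer fix a path $Q_j$, and let $z$ be its end in $Z$. Applying $(*)$ to the strands themselves shows that $z$ lies on a strand.

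Put $L_0=C$. Following $Q_j$ from $C$ to $z$, we find distinct indices $0=i_0,i_1,\dots,i_h$ with $z\in L_{i_h}$ and, for each $e\in[h]$, a *bridge* from $L_{i_{e-1}}$ to $L_{i_e}$. Here a bridge is a path that is internally disjoint from $L_0\cup\dots\cup L_p$ and lies in the layer, except possibly for an end in $C$.

By the pigeonhole principle, some $2p+1$ layers have the same sequence $i_0,\dots,i_h$. Number $2h+1$ of them in order as $1,\dots,2h+1$. For each $e\in[h]$, reroute $L_{i_e}$ as follows. Leave it by the $e$-th bridge of layer $e$, travel in $L_{i_{e-1}}$, and return by the $e$-th bridge of layer $2h+2-e$.

The first rerouted path travels in $C$. For $e\ge2$, the $e$-th travels strictly inside the segment vacated by the $(e-1)$-th. So the new paths are disjoint from each other and from the unchanged strands. None of them uses the part of $L_{i_h}$ in layer $h+1$, which contains a vertex of $Z$. By $(*)$ some solution misses that vertex, a contradiction. ∎

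**Corollary 7.** *For every $\mathcal H$ there is $c$ such that the models form a $c$-tame family in every labelled graph.*

*Proof.* Let $Z$ be a set of essential vertices of $U$. Let $M$ be a model in $G[U]$, with set $B$ of branch vertices. Then $M-B$ is a linkage with boundedly many paths, and replacing it by an equivalent linkage in $G[U]-B$ gives another model. By Theorem 5, $Z\setminus B$ has a balanced separator $S$ of bounded size in $G[U]-B$. Then $S\cup B$ is a balanced separator for $Z$ in $G[U]$. ∎

## 4. Proof of Theorem 2

For fixed $\mathcal H$ we can find a model in any given subgraph in polynomial time, if one exists: guess the branch vertices and their neighbours, and run the disjoint paths algorithm of [20].

**Lemma 8.** *Given $k\ge1$ and rational vertex weights $x\ge0$ of total at most $k$, we can find in polynomial time either a model of weight less than 1 or a hitting set of size $O_{\mathcal H}(k\log(2k)\log\log(4k))$.*

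*Proof.* Take $c$ from Corollary 7, and take $m$ such that every model is a union of at most $m$ paths. Put
$$g=3c+1,\qquad \eta=\frac1{2mg},\qquad \delta=\frac{\eta}{4g^2(c+1)},\qquad \varepsilon=\frac\delta6 .$$
First delete the at most $k/\varepsilon$ vertices of weight at least $\varepsilon$. Then repeat the following while the remaining graph has a model $M$.

If $x(M)<1$, output $M$. Otherwise $M$ contains a path of weight at least $1/m$. Let $G'$ be the component of the remaining graph that contains this path, and let $w=x(G')\ge1/m$. Choose disjoint subpaths $P_1,\dots,P_g$, each of weight at least $\eta$. Choose subpaths $R_i\subseteq P_i$ of weight between $\varepsilon$ and $2\varepsilon$.

For each pair $i<j$, maximise $\sum_Pf_P(1-x(P)/\delta)$ over fractional packings $f$ of $R_i$–$R_j$ paths in $G'$, with vertex capacities 1. This is a minimum-cost flow problem, so it has an integral optimum.

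**Case 1: every optimum exceeds $c$.** Then each pair $R_i,R_j$ is joined by $c+1$ disjoint paths, each of weight less than $\delta$. Let $L$ be the vertex set of all these paths and all the $R_i$. Then $x(L)\le 2g\varepsilon+g^2(c+1)\delta\le\eta/2$.

Apply Lemma 4 with $K_i=V(P_i)$, roots in the $R_i$, $q=c$, and $F=L\cup(V(M)\setminus\bigcup_iV(P_i))$. As $g>3c$, some set $(V(M)\setminus V(P_i))\cup L$ is feasible. Replace $M$ by a model in this set. Its weight is at most $x(M)-\eta/2$, so this case occurs only polynomially many times in a row.

**Case 2: the optimum for some pair $R,R'$ is at most $c$.** LP duality gives weights $y\ge0$ of total at most $c$ such that, with vertex lengths $\ell=y+x/\delta$, every $R$–$R'$ path in $G'$ has length at least 1.

Let $d(v)$ be the least length of a path from $R$ to $v$, counting both ends. For $0<t\le1/3$ put
$$A_t=\{v\in V(G'):d(v)-\ell(v)<t\},\qquad S_t=\{v\in A_t:d(v)\ge t\}.$$
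Then $R\subseteq A_t$, and no edge joins $A_t\setminus S_t$ to $G'-A_t$. Define $A'_t$ from $R'$ in the same way.

A vertex in $A_{1/3}\cap A'_{1/3}$ has $\ell>1/3$ and hence $y>1/6$. There are at most $6c$ such vertices, and their total weight is at most $6c\varepsilon\le w/2$. By symmetry we may therefore assume that $x(A_{1/3})\le3w/4$. Since $G'$ is connected, each $S_t$ is then non-empty.

Put $K=1/\delta+c/\varepsilon$. As $x(A_t)\ge\varepsilon$, we have $\int_0^t|S_u|\,du\le\ell(A_t)\le Kx(A_t)$. Thus
$$\psi(t):=\varepsilon+\frac1K\int_0^t|S_u|\,du\ \le\ 2x(A_t).$$
The function $-\ln\ln(2ew/\psi(t))$ increases by at most $\ln\ln(2ek/\varepsilon)$ on $[0,1/3]$. At some $t$ its derivative is at most three times this amount. For that $t$,
$$|S_t|\le 3K\,\psi(t)\ln\frac{2ew}{\psi(t)}\,\ln\ln\frac{2ek}\varepsilon
= O_{\mathcal H}(\log\log(4k))\cdot x(A_t)\ln\frac w{x(A_t)} .$$
The last step uses $x(A_t)\le3w/4$ and the fact that $z\ln(2ew/z)$ increases on $(0,2w]$.

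There are only linearly many distinct pairs $(A_t,S_t)$. Choose the one that minimises the ratio of $|S_t|$ to $x(A_t)\ln(w/x(A_t))$, up to a factor of two. Delete $S_t$, and charge $x(v)\ln(w/x(A_t))$ to each $v\in A_t$.

After the deletion, each charged vertex is deleted or lies in a component of weight at most $x(A_t)$. Since $x(A_t)\ge\varepsilon$, the charges to $v$ telescope to at most $x(v)\ln(k/\varepsilon)$. So the total charge is at most $k\ln(k/\varepsilon)$, which gives the claimed bound. ∎

To prove Theorem 2, run the ellipsoid method for $k=1,2,\dots$ on the polytope
$$\{x\in[0,1]^{V(G)}:\ x(V(G))\le k,\ \ x(M)\ge1\text{ for all models }M\}.$$
At each query point that satisfies the explicit constraints, Lemma 8 supplies a violated constraint or a hitting set. In polynomial time we therefore obtain a hitting set or a proof that the polytope is empty. It is non-empty for $k=\lceil\tau^*\rceil$, so we stop by then. ∎

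## 5. Half-integral packings from a haven

A *haven* of order $\theta$ assigns to each set $Z$ of fewer than $\theta$ vertices a component $\beta(Z)$ of $G-Z$, so that $\beta(Z')\subseteq\beta(Z)$ whenever $Z\subseteq Z'$. We identify $\beta(Z)$ with its vertex set.

**Theorem 9.** *There is an absolute constant $a'$ such that for every $c$ there is $\gamma>0$ with the following property. Let $\mathcal F$ be $c$-tame, and let $\beta$ be a haven of order $\theta\ge1$ such that every $\beta(Z)$ is feasible. Then $\mathcal F$ has a half-integral packing of size at least $\gamma\theta/\log^{a'}(2\theta)$.*

By decreasing $\gamma$ we may assume that $\theta$ is large.

We embed an expander in $G$ and attach to each of its nodes a connected cell of $G$ that depends on a vector of prices. Pruning shows that a member of $\mathcal F$ needs few cells. Brouwer's theorem then gives prices at which such members are spread evenly.

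### 5.1 An expander

A set $X$ is *well-linked* if $|A\cap B|\ge\min(|X\cap A|,|X\cap B|)$ for every separation $(A,B)$. Equivalently, any two subsets of $X$ of equal size are joined by that many disjoint paths. A graph with a well-linked set $X$ has treewidth $\Omega(|X|)$.

A multigraph has *expansion* $\alpha$ if every set $A$ of at most half its nodes has at least $\alpha|A|$ edges to the other nodes. We use two further known results.

**(T3)** (Strong path-of-sets systems; Chekuri and Chuzhoy [4].) There is an absolute constant $a_0$ with the following property. Let $N,r>2$, and let $G$ have treewidth $t\ge2$ with $t/\log^{a_0}t>a_0Nr^{48}$. Then $G$ has disjoint vertex sets $C_1,\dots,C_r$, sets $Y_i\subseteq C_i$ of size $N$ that are well-linked in $G[C_i]$, and $N$ disjoint paths, each containing exactly one vertex of each $Y_i$.

**(T4)** (The cut-matching game; Khandekar, Rao and Vazirani [12].) Let $N$ be even. In each round, one player bisects $[N]$ and the other answers with a perfect matching between the halves. The first player can ensure that after $r=O(\log^2N)$ rounds the union of the matchings has expansion $1/2$.

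**Lemma 10.** *There is an $r$-regular multigraph $\Gamma$ of expansion $1/2$ on $N$ nodes, where $\theta/\log^{O(1)}\theta\le N\le\theta/2$ and $r=O(\log^2N)$, and there are connected sets $S_v\subseteq V(G)$ with distinct roots $o_v\in S_v$, for $v\in V(\Gamma)$, such that:*

1. *$S_u$ meets $S_v$ whenever $u$ and $v$ are adjacent;*
2. *each vertex of $G$ lies in at most two of the $S_v$;*
3. *if $|Z|<N$, then $\beta(Z)$ contains at least $N/3-2|Z|$ roots.*

*Proof.* Put $p=\lfloor\theta/2\rfloor$, and choose $X$ of size $p$ with $\beta(X)$ minimal. We claim that
$$|X\setminus\beta(Z)|\le|Z|\quad\text{whenever }|Z|<p.\tag{1}$$
Let $K=\beta(X\cup Z)$. Its neighbourhood $\partial K$ lies in $(X\cap\beta(Z))\cup Z$, and $\beta(\partial K)=K$. If (1) fails, then $|\partial K|<p$. Any $p$-set $X'$ containing $\partial K$ and a vertex of $K$ then has $\beta(X')\subsetneq K\subseteq\beta(X)$, a contradiction.

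By (1), $X$ is well-linked. Let $G'$ be a minimal induced subgraph containing $X$ in which $X$ is well-linked. Apply (T3) to $G'$, with $N$ even and of the stated size, and with $r$ as in (T4).

Play the cut-matching game on the set of $N$ paths. In round $i$, answer with the matching given by disjoint paths in $G[C_i]$ between the two halves of $Y_i$. Let $\Gamma$ be the resulting multigraph. Assign each matching path to one of its two nodes. Let $S_v$ consist of the path $v$ and the matching paths assigned to it, and let $o_v$ be the vertex of the path $v$ in $Y:=Y_1$. Properties 1 and 2 hold.

For property 3 it suffices, by (1), to find at least $N/3$ disjoint $X$–$Y$ paths in $G'$. Suppose there are none. Call a separation $(A,B)$ of $G'$ *eligible* if $X\subseteq A$ and $|Y\cap A|\le|A\cap B|$. Choose an eligible separation of minimum order $q$, and subject to that with $A$ maximal. Menger's theorem gives $q<N/3$, so there is a vertex $z\notin A$.

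The set $X$ is not well-linked in $G'-z$. So $G'$ has a separation $(C,D)$ with $z\in C\cap D$ and $|C\cap D|\le\min(|X\cap C|,|X\cap D|)$. Since $X\subseteq A$ and $X$ is well-linked in $G'$, the separation $(A\cap C,B\cup D)$ has order at least $|C\cap D|$. By submodularity, $(A\cup C,B\cap D)$ has order at most $q$.

This last separation is not eligible, because $z\in C\setminus A$. As $Y$ is well-linked, it follows that $|Y\cap B\cap D|\le q$. By symmetry $|Y\cap B\cap C|\le q$. Hence $N\le3q$, a contradiction. ∎

Let $W_v$ be the union of $S_v$ and the sets $S_u$ for the neighbours $u$ of $v$. It is connected and contains the roots of $v$ and of its neighbours.

We also need a standard fact about deleting nodes from an expander. Write $e(A,B)$ for the number of edges between $A$ and $B$.

**Lemma 11.** *Let $D\subseteq V(\Gamma)$ with $r|D|\le N/25$. There is a set $V'\subseteq V(\Gamma)\setminus D$ such that $\Gamma[V']$ has expansion $1/4$, at most $5r|D|$ nodes lie outside $V'$, and at least $|D|/(2r)$ nodes of $D$ have a neighbour in $V'$.*

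*Proof.* Choose a maximal set $A\subseteq V(\Gamma)\setminus D$ with $|A|\le N/2$ and $e(A,V')\le|A|/4$, where $V'=V(\Gamma)\setminus(D\cup A)$. Expansion gives $|A|/2\le|A|/4+r|D|$, so $|A|\le4r|D|$. It also gives $e(A\cup D,V')\ge(|A|+|D|)/2$, so $e(D,V')\ge|D|/2$. This proves the last two assertions.

Suppose that $A'\subseteq V'$ violates expansion $1/4$ in $\Gamma[V']$. Maximality forces $|A\cup A'|>N/2$, while $|A\cup A'|\le(N+|A|)/2\le3N/5$. So at least $N/5$ edges leave $A\cup A'$. But at most $|A\cup A'|/4+r|D|<N/5$ edges do, a contradiction. ∎

### 5.2 Cells that depend on prices

**Lemma 12.** *For each price vector $\mu\in\mathbb R_{\ge0}^{V(\Gamma)}$ there are sets $T_v(\mu)\subseteq V(G)$, called cells, with the following properties.*

1. *$T_v(\mu)$ is empty, or is connected and contains $o_v$. It contains $W_v$ if $\mu_v\le1/2$, and it is empty if $\mu_v\ge1$.*
2. *If a vertex lies in two or more cells, then it lies in $W_v$ for each cell $T_v(\mu)$ that contains it.*
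3. *For each vertex $x$ and node $v$, the set $\{\mu:x\in T_v(\mu)\}$ is open.*
4. *There is a set $Z$ with $|Z|\le|\{v:\mu_v>1/2\}|$ such that the cells cover every component of $G-Z$ containing a root $o_v$ with $\mu_v\le1/2$.*

*Proof.* Order each $W_v$ as $x_1=o_v,x_2,\dots,x_n$, so that every initial segment is connected. Let $\sigma(v,x_i)$ be $2n(1-\mu_v)-(i-1)$, truncated to $[0,1]$. These numbers are all 1 if $\mu_v\le1/2$ and all 0 if $\mu_v\ge1$. If one is positive, then all earlier ones equal 1.

Fix coefficients $\alpha_{v,x}\in(1/2,1)$ for $x\in W_v$, and $\alpha_{y,x}\in(0,1/4)$ for ordered pairs of adjacent vertices of $G$. Choose them all algebraically independent over $\mathbb Q$. Given $h:V(G)\to[0,1]$, a vertex $x$ receives the following *offers*:

- $\alpha_{v,x}\,\sigma(v,x)$ from each node $v$ with $x\in W_v$;
- $\alpha_{y,x}\,h(y)$ from each neighbour $y$;
- two dummy offers of value 0.

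Consider the equations
$$h(x)=(\text{largest offer to }x)-(\text{second largest offer to }x),$$
where offers are counted with multiplicity. The right side is a contraction with constant $1/2$ in the maximum norm. So there is a unique solution $h$, and it is continuous in $\mu$.

If $h(x)>0$, then $x$ has a unique best offer. If that offer comes from a neighbour $y$, then $h(y)>h(x)$. Following best offers from $x$ therefore ends at a node, which we call the *owner* of $x$. Put
$$T_v(\mu)=\{x:v\text{ owns }x\}\cup\{x\in W_v:\sigma(v,x)>1/2\}.$$

A vertex owned by $v$ is joined, through vertices owned by $v$, to some $x_i\in W_v$ with $\sigma(v,x_i)>0$. All earlier vertices of $W_v$ lie in the cell. This gives property 1.

A vertex $x$ in two cells has $\sigma(u,x)>1/2$ for some $u$. It then has an offer above $1/4$, so its best offer comes directly from a node. This gives property 2. Property 3 holds because membership is certified by strict inequalities between continuous functions.

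For property 4, let $Z$ be the set of vertices whose two largest offers are equal and positive. A vertex outside $Z$ with a positive offer has $h>0$, so it makes positive offers to all its neighbours. Hence every vertex of the components in question has an owner.

It remains to bound $|Z|$. For each $z\in Z$, single out the coefficient of one of its two largest offers. Let $\mathbb K$ be the field generated over $\mathbb Q$ by all the other coefficients and by the prices that exceed $1/2$. Every $\sigma(v,x)$ lies in $\mathbb K$.

Once the two largest offers at each vertex are specified, $h$ solves a linear system over $\mathbb K$: the equations above for $x\notin Z$, and $h(z)=0$ for $z\in Z$. This system is strictly diagonally dominant, so all values of $h$ lie in $\mathbb K$. The tie at each $z\in Z$ now shows that its singled-out coefficient lies in $\mathbb K$ as well.

Thus $\mathbb K$ contains all the algebraically independent coefficients. Its list of generators omits $|Z|$ of them and adds $|\{v:\mu_v>1/2\}|$ numbers. Comparing transcendence degrees gives the bound. ∎

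We record three consequences of Lemmas 10 and 12.

**(a)** Each vertex lies in at most $2r+2$ cells.

**(b)** No vertex lies in the cells of three nodes that are pairwise at distance at least 3 in $\Gamma$.

**(c)** If $u$ and $v$ are adjacent, $\mu_u\le1/2$ and $T_v(\mu)\ne\emptyset$, then $T_u(\mu)$ and $T_v(\mu)$ both contain $o_v$.

### 5.3 Few cells suffice

Suppose that $\Gamma[V']$ has expansion $1/4$. Consider the lazy random walk on $V'$ that crosses each incident edge of $\Gamma[V']$ with probability $1/(2r)$. Its transition matrix is symmetric. By Cheeger's inequality there is $\ell=O(r^2\log N)$, independent of $V'$, such that all $\ell$-step transition probabilities are at least $1/(2|V'|)$. Put
$$\lambda=\max(2r+2,\ 2\ell+4,\ \lceil\ln N\rceil)=O(\log^5N),\qquad s=2(13c)^3\lambda^{14}.$$
A *certificate* at $\mu$ is a set of nodes whose cells have a feasible union.

**Lemma 13.** *Let $J$ be a certificate of minimum size at $\mu$. Suppose that $\Gamma[V']$ has expansion $1/4$ and that $\mu_v\le1/2$ for all $v\in V'$. Then at most $s$ nodes of $J$ lie in $V'$ or have a neighbour in $V'$.*

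*Proof.* Let $J'$ be the set of these nodes, and suppose that $n=|J'|>s$. By minimality, the nodes of $J$ have non-empty cells.

*Groups.* The graph $\Gamma[V']$ has diameter at most $\ell$. So $\Gamma$ has a subtree with at most $n\lambda$ nodes that contains $J'$, is rooted in $V'$, and whose nodes outside $V'$ are leaves belonging to $J'$.

Put $d=\lfloor n/(6c\lambda^3)\rfloor\ge2$. Repeatedly cut off a lowest rooted subtree with at least $d$ nodes, and keep any remainder as one more part. This partitions the tree into $g\le n\lambda/d+1\le13c\lambda^4$ subtrees, called *groups*, each with at most $\lambda d$ nodes. The top node $v_i$ of group $i$ lies in $V'$. By (c), the union $K_i$ of the cells of group $i$ is connected.

*Walks.* In one *trial*, choose a hub uniformly from $V'$. Then, from each $v_i$, choose a random walk of length $\ell$ conditioned to end at the hub. Each walk has at most twice its unconditioned probability. The transition matrix is doubly stochastic and the $v_i$ are distinct, so the expected number of walks that visit a given node is at most $2(\ell+1)$.

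Perform $g^2\lambda$ independent trials. By Hoeffding's inequality, the average number of walks per trial that visit a given node exceeds $2\ell+3$ with probability at most $e^{-2\lambda}\le N^{-2}$. Fix an outcome in which this happens at no node. Let $R$ be the set of all visited nodes. Then $|R|\le g^3\lambda^2\le s/2$.

*Pruning.* Let $F$ be the union of the cells of $R\cup(J\setminus J')$, and root $K_i$ at $o_{v_i}$. The set $F\cup\bigcup_iK_i$ is feasible.

Let $S$ be a set of at most $c$ vertices. By (a), it meets the cells of at most $c\lambda$ nodes. At most $c\lambda$ groups contain one of these nodes, and in some trial at most $c\lambda(2\ell+3)$ walks visit one. So all but at most $c\lambda^2$ of the $K_i$ avoid $S$ and, by (c), have their roots joined in $G[F]-S$ to the root of the hub of that trial.

By Lemma 4, the set $R\cup(J\setminus J')$ together with at most $3c\lambda^2$ groups is a certificate. Its size is at most
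$$|J|-n+s/2+3c\lambda^3d\ \le\ |J|-n/2+s/2\ <\ |J|,$$
a contradiction. ∎

### 5.4 Proof of Theorem 9

Let $b=\lfloor N/(100r)\rfloor$, and let $\Delta$ be the simplex of price vectors with sum $b$.

*Certificates exist.* At any $\mu\in\Delta$, at most $2b$ prices exceed $1/2$. So the set $Z$ of Lemma 12 has size at most $2b$, and $\beta(Z)$ contains at least $N/3-4b>2b$ roots. One of them belongs to a node of price at most $1/2$. Hence the cells cover the feasible set $\beta(Z)$.

*The fixed point.* By property 3 of Lemma 12, each $\mu\in\Delta$ has an open neighbourhood whose points $\mu'$ satisfy $\|\mu'-\mu\|_\infty<1/4$ and $T_v(\mu)\subseteq T_v(\mu')$ for all $v$. Cover $\Delta$ by the neighbourhoods of finitely many points $\mu^i$, and take a subordinate partition of unity $(\varphi_i)$. Let $J_i$ be a minimum certificate at $\mu^i$. Define the *load* of a node $v$ by
$$L_v(\mu)=\sum_{i:\,v\in J_i}\varphi_i(\mu).$$
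By Brouwer's theorem, the map sending $\mu$ to the point of $\Delta$ nearest to $\mu+L(\mu)$ has a fixed point $\mu^*$. This point maximises $\langle\mu,L(\mu^*)\rangle$ over $\Delta$. So at $\mu^*$ every node of positive price has the maximum load $L^*$, and $L^*>0$.

Let $J$ be the random set that equals $J_i$ with probability $\varphi_i(\mu^*)$. Every possible value of $J$ is a certificate at $\mu^*$, and its nodes have non-empty cells at $\mu^*$. Moreover $\Pr[v\in J]\le L^*$, with equality whenever $\mu^*_v>0$.

*The load is small.* Each node of positive price has a non-empty cell, so its price is less than 1. Hence more than $b$ nodes have positive price. Choose a set $D$ of such nodes that includes all nodes of price above $1/4$ and satisfies $b\le|D|\le4b$. Take $V'$ from Lemma 11.

If $\varphi_i(\mu^*)>0$, then $\mu^i_v\le1/2$ for all $v\in V'$. So Lemma 13 applies to $J_i$ at $\mu^i$. At least $|D|/(2r)$ nodes of $D$ have a neighbour in $V'$, and each has load $L^*$. Therefore
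$$L^*\le\frac{2rs}{|D|}\le\frac{2rs}b,\qquad \mathbb E|J|\le s+5r|D|L^*\le11r^2s .$$

*The packing.* Call a possible value of $J$ *small* if it has at most $22r^2s$ nodes. By Markov's inequality, $J$ is small with probability at least $1/2$. Choose a maximal collection of small values that are pairwise at distance at least 3 in $\Gamma$, and let $k$ be its size.

At most $44r^4sk$ nodes are within distance 2 of the union of this collection, and every small value contains one of them. Hence $1/2\le44r^4sk\,L^*$, which gives
$$k\ge\frac{b}{176\,r^5s^2}=\Omega\!\left(\frac{\theta}{c^6\log^{O(1)}\theta}\right).$$
For each chosen certificate, take a member of $\mathcal F$ inside the union of its cells at $\mu^*$. By (b), these members form a half-integral packing. ∎

## 6. Proof of Theorem 1

Write $\tau$ for the minimum size of a hitting set. Take $a'$ and $\gamma$ from Theorem 9, and put $a=a'+1$.

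**Theorem 14.** *A $c$-tame family of connected subgraphs with $\tau=t\ge1$ has a half-integral packing of size at least $\gamma t/\log^a(4t)$.*

*Proof.* We use induction on $t$. Let $X$ be a minimum hitting set, and put $\Lambda=\log(4t)\ge2$.

Suppose first that for some $Z$ with $|Z|\le t/\Lambda$, each component of $G-Z$ contains at most half of $X$. The members inside each component form a $c$-tame family with hitting number at most $t/2$, and these hitting numbers sum to at least $t-|Z|$. By induction there is a packing of size at least
$$\frac{\gamma t(1-1/\Lambda)}{(\Lambda-1)^a}\ge\frac{\gamma t}{\Lambda^a}.$$

Otherwise, for each $Z$ with $|Z|\le t/\Lambda$, let $\beta(Z)$ be the component containing more than half of $X$. This is a haven of order $\lfloor t/\Lambda\rfloor+1$. Each $\beta(Z)$ is feasible, since otherwise $Z\cup(X\setminus\beta(Z))$ would be a hitting set smaller than $X$. Theorem 9 now gives the packing. ∎

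With Corollary 7, this proves Theorem 1 when $\mathcal H$ consists of one connected graph. Hitting sets for different members of $\mathcal H$ can be united. So it remains to treat a single graph $H$ with $q\ge2$ components.

Choose one tameness constant for $H$ and all unions of its components. Choose $\theta=O_H(k\log^a(2k))$ so that Theorem 9 gives $k$ members at order $\theta$, and Theorem 14 gives $k$ members whenever $t\ge\theta$. We show by induction on $q$ that there are increasing constants $C_q$ such that $\tau\ge C_q\theta$ forces a half-integral packing of size $k$. We may take $C_1=1$.

Suppose there is no such packing, and put $T=C_{q-1}\theta$. For $\emptyset\ne I\subseteq[q]$, let $\tau_I(U)$ be the hitting number in $G[U]$ for models of the union of the components indexed by $I$. Write $\tau(U)=\tau_{[q]}(U)$, and note that $\tau(U)\le\tau_I(U)$.

Let $U_1,U_2$ be disjoint vertex sets, and let $I_1,I_2$ be non-empty sets partitioning $[q]$. Then
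$$\min\big(\tau_{I_1}(U_1),\ \tau_{I_2}(U_2)\big)<T,$$
since otherwise induction gives two packings whose members we can pair up. Call $U$ *heavy* if $\tau(U)\ge T$. The inequality has two consequences:

- no two heavy sets are disjoint;
- if $U_1,U_2$ are disjoint and no edge joins them, then $\tau(U_1\cup U_2)\le\tau(U_1)+\tau(U_2)+2^qT$.

Suppose that $|Z|<\theta$ and no component of $G-Z$ is heavy. If some union of components is heavy, take a minimal one, $U$. It is the union of two non-heavy unions of components, so $\tau(U)<(2+2^q)T$. The rest of $G-Z$ is not heavy. Whether or not $U$ exists, we obtain $\tau(V(G))<\theta+(3+2^{q+1})T$.

Put $C_q=(4+2^{q+1})C_{q-1}$. If $\tau(V(G))\ge C_q\theta$, then $G-Z$ has a heavy component whenever $|Z|<\theta$. Since heavy sets pairwise intersect, these components form a haven of order $\theta$, and each of them is feasible. Theorem 9 does not require the members of the family to be connected, so it gives a packing of size $k$. This contradiction proves Theorem 1. ∎

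## 7. Remarks

Theorem 14 applies beyond minors. For example, odd cycles form a 2-tame family. Let $Z$ be a set of at least two essential vertices, all of which lie on some odd cycle $C$. Choose $z,z'\in Z$ so that each of the two arcs of $C-\{z,z'\}$ contains at most half of $Z$. A path between these arcs, internally disjoint from $C$, would create an odd cycle missing $z$ or $z'$. So $\{z,z'\}$ is a balanced separator. Reed's half-integral theorem for odd cycles [17] therefore holds with a bound $O(k\log^a(2k))$.

The exponent $a$ in our proof is large, and we do not know whether $a=1$ suffices. The proof of Theorem 1 is not algorithmic, and Theorem 2 does not cover vertex costs.

## References

1. N. Bansal, D. Reichman, S. W. Umboh, LP-based robust algorithms for noisy minor-free and bounded treewidth graphs, SODA 2017.
2. H. Bruhn, F. Joos, O. Schaudt, Erdős–Pósa property for labeled minors: 2-connected minors, *SIAM J. Discrete Math.* 35 (2021).
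3. W. Cames van Batenburg, T. Huynh, G. Joret, J.-F. Raymond, A tight Erdős–Pósa function for planar minors, *Advances in Combinatorics* (2019).
4. C. Chekuri, J. Chuzhoy, Polynomial bounds for the grid-minor theorem, *J. ACM* 63 (2016).
5. C. Chekuri, J. Chuzhoy, Degree-3 treewidth sparsifiers, SODA 2015.
6. F. V. Fomin, D. Lokshtanov, N. Misra, S. Saurabh, Planar F-deletion: approximation, kernelization and optimal FPT algorithms, FOCS 2012.
7. M. Gorsky, M. T. Seweryn, S. Wiederrecht, The price of homogeneity is polynomial, arXiv:2602.01882.
8. B. M. P. Jansen, M. Włodarczyk, Lossy planarization: a constant-factor approximate kernelization for planar vertex deletion, STOC 2022.
9. T. Kaiser, Transversals of $d$-intervals, *Discrete Comput. Geom.* 18 (1997).
10. K. Kawarabayashi, A. Sidiropoulos, Polylogarithmic approximation for minimum planarization (almost), FOCS 2017.
11. K. Kawarabayashi, R. Thomas, P. Wollan, A new proof of the flat wall theorem, *J. Combin. Theory Ser. B* 129 (2018).
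12. R. Khandekar, S. Rao, U. Vazirani, Graph partitioning using single commodity flows, *J. ACM* 56 (2009).
13. C.-H. Liu, Packing topological minors half-integrally, *J. London Math. Soc.* 106 (2022).
14. L. Lovász, A homology theory for spanning trees of a graph, *Acta Math. Acad. Sci. Hungar.* 30 (1977).
15. C. Paul, E. Protopapas, D. M. Thilikos, S. Wiederrecht, Obstructions to Erdős–Pósa dualities for minors, FOCS 2024; arXiv:2407.09671.
16. E. Protopapas, D. M. Thilikos, S. Wiederrecht, The Erdős–Pósa property for colorful minors, arXiv:2609.04956.
17. B. Reed, Mangoes and blueberries, *Combinatorica* 19 (1999).
18. N. Robertson, P. D. Seymour, Graph minors V, *J. Combin. Theory Ser. B* 41 (1986).
19. N. Robertson, P. D. Seymour, Graph minors X, *J. Combin. Theory Ser. B* 52 (1991).
20. N. Robertson, P. D. Seymour, Graph minors XIII, *J. Combin. Theory Ser. B* 63 (1995).
21. N. Robertson, P. D. Seymour, Graph minors XX, *J. Combin. Theory Ser. B* 92 (2004).
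22. N. Robertson, P. D. Seymour, Graph minors XXI and XXII, *J. Combin. Theory Ser. B* 99 (2009) and 102 (2012).
23. P. D. Seymour, Packing directed circuits fractionally, *Combinatorica* 15 (1995).
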